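\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\bP{\mathbb P}
\def\RR{\mathcal R}
\def\CC{\mathcal C}
\def\EE{\mathcal E}
\def\MM{\mathcal M}
\def\eps{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\diam}{\operatorname{diam}}

\title{Fluctuations of the capacity of a tree-indexed random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of the capacity of the range of a simple random walk on $\Z^d$ indexed by a uniform plane tree with $n$ edges, in every dimension $d\ge 6$, that is, whenever a law of large numbers holds. They are Gaussian for $d\ge 8$. The variance is linear for $d\ge 9$, and equivalent to a multiple of $n\log n$, which we compute, for $d=8$. In dimensions $6$ and $7$ the limit is a renormalized Coulomb energy of the integrated super-Brownian excursion, and is not Gaussian. The proof rests on a sharp comparison between the interaction of two ranges and a sum of Green's functions.
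\end{abstract}

\section{Introduction}
Let $T_n$ be a uniform rooted plane tree with $n$ edges, or equivalently a critical geometric Galton--Watson tree conditioned to have $n+1$ vertices. Attach to its edges independent uniform unit vectors of $\Z^d$, and let $V_v$ be the sum of these vectors along the path from the root to the vertex $v$. The set $\RR_n:=\{V_v:v\in T_n\}$ is the range of the tree-indexed (or critical branching) random walk. Le Gall and Lin \cite{LGL15,LGL16} found the first order of its cardinality in all dimensions. Our subject is its Newtonian capacity
$$\CC_n:=\cp(\RR_n),\qquad \cp(A):=\sum_{x\in A}e_A(x),$$
where $e_A(x)$ is the probability that a simple random walk started at $x\in A$ never returns to $A$.

For the range of an ordinary random walk the corresponding picture is complete. The law of large numbers is due to Jain and Orey \cite{JO}. Limit laws were found by Chang \cite{Chang} in dimension $3$, by Asselah, Schapira and Sousi \cite{ASS18,ASS19} in dimensions $d\ge6$ and $d=4$, and by Schapira \cite{Sch} in dimension $5$, where the variance is of order $n\log n$.

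For trees, to our knowledge, only the first order was known. When $3\le d\le5$, Bai and Hu \cite{BH23} showed that $n^{-(d-2)/4}\CC_n$ has a random limit. When $d\ge 6$, Bai and Wan \cite{BW} showed that $\CC_n/(\lambda_nn)\to1$ in probability, where for some $\gamma_d>0$,
$$\lambda_n:=\gamma_d\quad\text{if }d\ge7,\qquad \lambda_n:=\frac{\gamma_6}{\log n}\quad\text{if }d=6.$$
(We recover this along the way, with $\gamma_6=2\pi^3/27$.) The closest second order result is again due to Bai and Hu \cite{BH25}. For the same offspring and step distributions as here, they consider the number of new sites visited by a walk indexed by an infinite tree. They prove that its variance is linear for $d>8$, obtain a central limit theorem for $d>16$, and name the capacity as a further quantity to be studied.

We settle the question of the fluctuations of $\CC_n$ for all $d\ge6$. Set
$$\varphi_n:=\begin{cases}\sqrt n&\text{if }d\ge9,\\ \sqrt{n\log n}&\text{if }d=8,\\ n^{3/4}&\text{if }d=7,\\ n/(\log n)^2&\text{if }d=6.\end{cases}$$

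\begin{theoremA}
For every $d\ge6$ there is $\sigma_d>0$ such that $\var(\CC_n)\sim\sigma_d^2\,\varphi_n^2$. Moreover,
$$\sigma_8^2=\frac{17\cdot 2^{16}}{27\,\pi^8}\,\gamma_8^4 .$$
\end{theoremA}

To describe the limit laws, let $\mu_n$ be the measure on $\Z^d$ obtained by putting mass $1/2$ at the positions of both endpoints of each edge. After dividing mass by $n$ and space by $n^{1/4}$, it converges in law to a random probability measure $\MM$ on $\R^d$, a dilation of the integrated super-Brownian excursion of Aldous \cite{Ald93}. Let $G(x)\sim c_d|x|^{2-d}$ be the Green's function of the simple random walk. For $d\in\{6,7\}$, we will see that the following limit exists in $L^2$:
\begin{equation}\label{def.Xi}
\Xi:=\lim_{\delta\to0}\big(\Xi_\delta-\E[\Xi_\delta]\big),\qquad \Xi_\delta:=\iint\frac{c_d}{(|x-y|\vee\delta)^{d-2}}\,\MM(dx)\MM(dy).
\end{equation}

\begin{theoremB}
The variables $(\CC_n-\E[\CC_n])/\varphi_n$ converge in law, and with all moments, to $\mathcal N(0,\sigma_d^2)$ if $d\ge8$, and to $-\gamma_d^2\,\Xi$ if $d\in\{6,7\}$. The variable $\Xi$ is not Gaussian. When $d\ge8$, one may replace $\E[\CC_n]$ by $\gamma_dn$.
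\end{theoremB}

For $d\le 8$ both results go through a comparison with the energy $\EE_n:=\sum_{x,y}\mu_n(x)G(x-y)\mu_n(y)$.

\begin{theoremC}
For $d\in\{6,7,8\}$, one has $\var(\CC_n+\lambda_n^2\EE_n)=o(\varphi_n^2)$. When $d=8$ this variance is $O(n)$.
\end{theoremC}

The idea behind Theorem C comes from Schapira's proof of \cite[Theorem 7.1]{Sch}. There a range is cut into mesoscopic pieces. From a distance each piece is felt only through its capacity, which is close to a constant times its length. This turns an intersection probability into a constant times a sum of Green's functions, with an error small enough to compute covariances. We apply the same principle to the defect of additivity of the capacity.

Three more ingredients are needed on a tree. First, time intervals no longer give independent pieces. We use instead a discrete form of Aldous' splitting of the continuum tree in three \cite{Ald94}. It leads to a solvable recurrence, of the kind met in the analysis of Quicksort \cite{HN}. Second, we bound all moments of the interaction between two pieces, by sharing the edges of a diagram among four families. Third, in dimension $8$ we compute the variance of $\EE_n$ through a martingale, which displays the constant as a sum of two positive terms. Comparing a functional of the range with a renormalized quadratic functional goes back to Le Gall \cite{LG86}, and to \cite{ASS19} for the capacity. The exact splitting uses the geometric offspring law, and we do not treat other laws.

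Section \ref{sec.prelim} contains known estimates and the splitting. In Section \ref{sec.scheme} we reduce Theorem A to Theorem C and four propositions. Three of these are proved in Sections \ref{sec.mom} and \ref{sec.two}, Theorem C in Section \ref{sec.C}, and the last proposition in Section \ref{sec.eight}. Theorem B is proved in Section \ref{sec.B}.

\section{Preliminaries}\label{sec.prelim}
\subsection{Notation}
We write $|x|$ for the Euclidean norm, $\|\cdot\|_p$ for the $L^p$-norm (always with $p<\infty$), and $f_\alpha(x):=(1+|x|)^{-\alpha}$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $d$ and on exponents such as $p$ and $\alpha$. For measures $\nu,\nu'$ and a function $f$ on $\Z^d$, let $|\nu|$ be the total mass, and
$$\langle\nu,f\rangle:=\sum_x\nu(x)f(x),\qquad f[\nu,\nu']:=\sum_{x,y}\nu(x)f(x-y)\nu'(y).$$

From now on a tree $T$ comes with the positions of its vertices. We denote by $|T|$ its number of edges, and by $\cp(T)$, $e_T$ and $\diam(T)$ the capacity, equilibrium measure and Euclidean diameter of its range. The measure $\mu_T$, of mass $|T|$, is defined as $\mu_n$, and $\EE(T):=G[\mu_T,\mu_T]$. A \emph{functional} is a real function of $T$ which does not depend on the root or on the planar order, and is invariant under the isometries of $\Z^d$.

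\subsection{Green's function, capacity and plane trees}
The following facts on the simple random walk $(S_\ell)$ are standard, see \cite{LL}. One has $G(x)=c_d|x|^{2-d}+O(|x|^{-d})$. Thus for $r\ge1$, the truncation $G^r:=G\wedge(c_dr^{2-d})$ has Lipschitz constant $O(r^{1-d})$, and
\begin{equation}\label{trunc}
0\le G-G^r\lesssim r^\eta f_{d-2+\eta},\qquad 0\le\eta\le1.
\end{equation}
By the local central limit theorem, for $0\le\alpha<d$,
\begin{equation}\label{smooth}
\sup_x\E[f_\alpha(x+S_\ell)]\lesssim(1+\ell)^{-\alpha/2},\qquad \E[G(S_\ell)]\sim\frac2{d-2}\Big(\frac d{2\pi}\Big)^{d/2}\ell^{1-d/2}.
\end{equation}
For finite sets $A\subseteq B$, one has $e_B\le e_A\le1$ on $A$, and $G*e_A=1$ on $A$. The variational formula for the capacity gives
\begin{equation}\label{variational}
\cp(T)\ge |T|^2/\EE(T).
\end{equation}

We turn to trees. The law of $T_n$ is invariant under re-rooting at a uniform corner. The positions $V(0),\dots,V(2n)$ read along the contour satisfy $\|V(i)-V(j)\|_p\lesssim|i-j|^{1/4}$, and converge after rescaling to the head of the Brownian snake \cite{JM,LGM}. This gives the convergence to $\MM$ mentioned above and, by Kolmogorov's criterion,
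\begin{equation}\label{diam}
\|\diam(T_n)\|_p\lesssim n^{1/4}.
\end{equation}
Finally, fix a rooted plane tree with $\ell\le n$ edges. The expected number of subtrees of $T_n$ which contain the root and have this shape is
\begin{equation}\label{count}
q_n(\ell):=(2\ell+1)\prod_{j=1}^\ell\frac{n+1-j}{n+1+j}\le(2\ell+1)e^{-\ell^2/(n+1)}.
\end{equation}
Indeed, one has to graft $2\ell+1$ plane trees with $n-\ell$ edges in total. There are $\frac{2\ell+1}{2n+1}\binom{2n+1}{n-\ell}$ ways to do so, and the case $\ell=0$ gives the total number of trees.

\subsection{Basic tools}
Let $b_k:=4^{-k}\binom{2k}k$, which decreases and is equivalent to $(\pi k)^{-1/2}$. For $n\ge0$, let $(n_1,n_2,n_3)$ be a random triple of nonnegative integers with sum $n$, such that
\begin{equation}\label{sizes}
\bP[(n_1,n_2,n_3)=(i,j,k)]=\frac{b_ib_jb_k}{(2n+1)b_n},\qquad\text{and thus}\qquad \bP[n_1=k]=\frac{b_k}{(2n+1)b_n}.
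\end{equation}
The normalization and the marginal both follow from $\sum_k b_kz^k=(1-z)^{-1/2}$.

\begin{lemma}\label{lem.split}
Given $(n_1,n_2,n_3)$, let $T^1,T^2,T^3$ be independent copies of $T_{n_1},T_{n_2},T_{n_3}$. Pick a uniform vertex in each, translate each tree to bring this vertex to the origin, and identify the three vertices. Up to root, planar order and translation, the result is distributed as $T_n$.
\end{lemma}
\begin{proof}
Represent the root of a plane tree with $n$ edges by a pendant half-edge, or leg, labelled $1$. Insert two more legs, labelled $2$ and $3$ in contour order. There are $\binom{2n+2}2$ ways to do so, whatever the tree. There is a unique vertex $o$ from which the three legs are reached in three different directions. Cut the cyclic order at $o$ just before each of these directions. This yields three plane trees, each rooted by one leg and having a marked vertex.

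Conversely, given three such trees, open each at its marked vertex just before the direction of its leg, and concatenate them. So we have a bijection. There are $4^kb_k$ rooted plane trees with $k$ edges and a marked vertex, which gives \eqref{sizes}. The increments are independent and symmetric, so the orientation of the edges plays no role.
\end{proof}

\begin{lemma}\label{lem.rec}
Given a real sequence $(x_n)_{n\ge0}$, let $t_n:=x_n-3\E[x_{n_1}]$, and $a_n:=3\E[x_{n_1}]/n$ for $n\ge1$. Then
$$x_n=na_n+t_n\quad(n\ge1),\qquad a_n-a_{n-1}=\frac{3t_n}{2n(n-1)}\quad(n\ge2).$$
\end{lemma}
\begin{proof}
The first identity is the definition. By \eqref{sizes},
\begin{equation}\label{partial}
3\sum_{k\le n}b_kx_k=n(2n+1)b_na_n.
\end{equation}
Subtract the same identity for $n-1$, and use $(2n-1)b_{n-1}=2nb_n$. This gives $3x_n=n(2n+1)a_n-2n(n-1)a_{n-1}$, from which the second identity follows.
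\end{proof}

The splitting can be iterated. For $m\ge1$, split again every part with more than $m$ edges, until none is left. We call the final parts the \emph{$m$-pieces}. They partition the edges and, given their sizes, they are independent uniform trees. The expected number $x_k$ of $m$-pieces of $T_k$ is finite, equals $1$ for $k\le m$, and satisfies $t_k=0$ for $k>m$. Lemma \ref{lem.rec} gives $x_k=3k/m$ for $k>m$. Hence
\begin{equation}\label{pieces}
\E[\text{number of $m$-pieces of }T_k]\le 3n/m,\qquad\text{for all }k,m\le n.
\end{equation}

For a functional $F$, write $F_n:=F(T_n)$. In the coupling of Lemma \ref{lem.split}, we call $\tau_n:=F_n-\sum_iF(T^i)$ the \emph{toll} of $F$.

\begin{lemma}\label{lem.toll}
Let $F$ be a functional and $\theta>0$.
\begin{enumerate}
\item[(i)] If $n\ge2$ and $\|\tau_k\|_2\le A(k+1)^\theta$ for all $k\le n$, then $\var(F_n)$ is at most $C_\theta A^2$ times $n$, $n(\log n)^2$ or $n^{2\theta}$, according as $\theta<\frac12$, $\theta=\frac12$ or $\theta>\frac12$.
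\item[(ii)] Suppose that this bound holds for all $k$. If $\theta<1$, then $\E[F_n]=an+O(n^\theta)$ for some $a$. If $\theta=1$, then $\E[F_n]=O(n\log n)$. If $\theta<\frac12$, then $\var(F_n)/n$ converges.
\item[(iii)] Let $(\psi_n)$ be positive and regularly varying with index at least $\frac12$. If $\var(F_n)\lesssim\psi_n^2$ and $\|\tau_n\|_p\lesssim\psi_n$ for all $p$, then $\|F_n-\E[F_n]\|_p\lesssim\psi_n$ for all $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem.rec} to $x_k=\E[F_k]$, so that $t_k=\E[\tau_k]$. This gives the claims on the mean. It also gives $|x_k-ka_n|\le\frac52\max_{j\le n}|t_j|$ for $0\le k\le n$ (note that $t_0=-2x_0$). Thus the toll $\overline\tau_n$ of the centered functional $\overline F(T):=F(T)-x_{|T|}$ satisfies
\begin{equation}\label{center}
|\overline\tau_n-\tau_n|\le10\max_{j\le n}|\E[\tau_j]|.
\end{equation}
Let $v_k:=\var(F_k)$ and $w_n:=3\E[v_{n_1}]/n$. By conditional independence, $\sum_i\overline F(T^i)$ has second moment $nw_n$. Cauchy--Schwarz and Lemma \ref{lem.rec} give, for $2\le k\le n$,
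\begin{equation}\label{var.rec}
\Big|\frac{v_k}k-w_k\Big|+k|w_k-w_{k-1}|\lesssim A^2k^{2\theta-1}+Ak^{\theta-1/2}\sqrt{w_k}.
\end{equation}
Since $F_0$ and $F_1$ are deterministic, $w_1=0$. So $w^*:=\max_{k\le n}w_k$ satisfies
$$w^*\lesssim A^2\sum_{k\le n}k^{2\theta-2}+A\sqrt{w^*}\sum_{k\le n}k^{\theta-3/2},$$
which proves (i). When $\theta<\frac12$ the increments of $(w_k)$ are summable, which completes (ii).

For (iii), start from $p=2$ and increase $p$ by steps of $\frac12$. For nonnegative $z_1,\dots,z_4$ one has $(\sum z_i)^p\le\sum z_i^p+C\sum_{i\ne j}z_i^{p-1}z_j$. Apply this to the three $|\overline F(T^i)|$ and $|\overline\tau_n|$. All mixed terms have expectation $O(\psi_n^p)$, by the induction hypothesis together with conditional independence or H\"older's inequality. Thus $y_n:=\E[|\overline F(T_n)|^p]$ satisfies $y_n-3\E[y_{n_1}]\le C\psi_n^p$. By Lemma \ref{lem.rec}, $y_n\lesssim\psi_n^p+n\sum_{k\le n}\psi_k^p/k^2\lesssim\psi_n^p$, as $p>2$.
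\end{proof}

\section{Scheme of proof of Theorem A}\label{sec.scheme}
\subsection{A decomposition of the capacity}
In the setting of Lemma \ref{lem.split}, write $e_i:=e_{T^i}$ and $\mu^i:=\mu_{T^i}$. The tolls of $\cp$ and $\EE$ are respectively $-\chi_n$ and $I_n$, where
$$\chi_n:=\sum_i\cp(T^i)-\CC_n,\qquad I_n:=\sum_{i\ne j}G[\mu^i,\mu^j].$$
Let $e$ be the equilibrium measure of the union of the three ranges. Write $e=\hat e_1+\hat e_2+\hat e_3$, by assigning each site to the first range containing it. The next identity is a variant of \cite[Proposition 1.6]{ASS19}.

\begin{lemma}\label{lem.chi}
One has $\hat e_i\le e_i$ for each $i$, and
$$\chi_n=\sum_i|e_i-\hat e_i|=\sum_{i\ne j}G[\hat e_i,e_j].$$
\end{lemma}
\begin{proof}
The inequality is monotonicity, and the first equality follows from it. On the range of $T^j$, both $G*e$ and $G*e_j$ equal $1$. Hence $\cp(T^j)=G[e,e_j]=|\hat e_j|+\sum_{i\ne j}G[\hat e_i,e_j]$. Now sum over $j$.
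\end{proof}

\subsection{The intermediate results}
The basic estimate concerns $J_n^\alpha:=\sum_{i\ne j}\sum_{v\in T^i,\,w\in T^j}f_\alpha(V_v-V_w)$.

\begin{proposition}\label{prop.mom}
For $0\le\alpha<d\wedge8$ and all $p$, one has $\|J_n^\alpha\|_p\lesssim(n+1)^{2-\alpha/4}$.
\end{proposition}

For $i\neq j$, both $f_\alpha[e_i,e_j]$ and $f_\alpha[\mu^i,\mu^j]$ are $O(J_n^\alpha)$; for the latter, associate to each edge its endpoint further from the root. Set
$$\kappa:=\frac{10-d}4\quad\text{if }d\le8,\qquad \kappa:=\frac14\quad\text{if }d\ge9.$$
Taking $\alpha=(d-2)\wedge7$, we get
\begin{equation}\label{tolls}
\|\chi_n\|_p+\|I_n\|_p\lesssim(n+1)^\kappa .
\end{equation}
By Lemma \ref{lem.toll}, $\E[\EE_n]$ is $O(n)$ if $d\ge7$ and $O(n\log n)$ if $d=6$. The same lemma, together with \eqref{variational} and Jensen's inequality, gives
\begin{equation}\label{mean}
\E[\CC_n]=\gamma_dn+O(n^\kappa)\ \text{ with }\gamma_d\in(0,1]\quad(d\ge7),\qquad \E[\CC_n]\gtrsim \frac n{\log n}\quad(d=6).
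\end{equation}
It also shows that $\var(\CC_n)/n$ has a limit $\sigma_d^2$ when $d\ge9$.

\begin{proposition}\label{prop.pos}
For $d\ge9$, one has $\sigma_d>0$.
\end{proposition}

The last two results deal with the energy.

\begin{proposition}\label{prop.low}
For $d\in\{6,7\}$, the limit \eqref{def.Xi} exists in $L^2$, and is neither constant nor Gaussian. Moreover, $n^{-\kappa}(\EE_n-\E[\EE_n])$ converges to $\Xi$ in law and with all moments.
\end{proposition}

\begin{proposition}\label{prop.eight}
For $d=8$, one has $\var(\EE_n)\sim\frac{17\cdot2^{16}}{27\pi^8}\,n\log n$.
\end{proposition}

Theorem A for $d\ge9$ is Proposition \ref{prop.pos}. For $d\le8$ it follows from Theorem C and the last two propositions, with $\sigma_d^2=\gamma_d^4\var(\Xi)$ when $d\in\{6,7\}$.

\section{Proof of Proposition \ref{prop.mom}}\label{sec.mom}
We may take $p$ to be a positive integer, condition on the sizes, and consider only $(i,j)=(1,2)$. Given the unrooted tree, the root is a vertex chosen proportionally to its degree, so the law of a uniform vertex has density at most $2$ with respect to that of the root. We may therefore assume that $T^1$ and $T^2$ are glued at their roots.

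Expand the $p$-th power as a sum over $v_1,\dots,v_p\in T^1$ and $w_1,\dots,w_p\in T^2$. Let $\mathbf t$ be the subtree spanned by $v_1,\dots,v_p$ and the root $v_0$, and let $\ell$ be its number of edges. By \eqref{count}, each possible marked shape carries a weight at most $2(\ell+1)e^{-\ell^2/(n+1)}$. We read the factor $\ell+1$ as a sum over an additional vertex $o\in\mathbf t$.

Seen from $o$, the tree $\mathbf t$ can be represented by an ordered binary tree with root $o$, with $p$ internal nodes, and with leaves $v_0,\dots,v_p$. Its $2p$ branches have nonnegative integer lengths, with sum $\ell$. Branches of length zero take care of larger degrees and of coincidences. This binary tree and its lengths determine $(\mathbf t,v_0,\dots,v_p,o)$ up to at most $p!$ planar orders. Do the same in $T^2$. Up to a constant, we have to bound finitely many sums of the form
\begin{equation}\label{diagram}
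\sum_{(\ell_b)}\ \prod_be^{-\ell_b^2/(n+1)}\cdot\Pi,\qquad \Pi:=\E\Big[\prod_{i=1}^pf_\alpha(V_{v_i}-V_{w_i})\Big],
\end{equation}
where $b$ runs over the $4p$ branches, which carry independent increments distributed as $S_{\ell_b}$.

Let $\mathcal B$ be the family of the $p$ left branches of the first binary tree, and condition on the increments of all other branches. Deleting $\mathcal B$ from this tree leaves $p+1$ components, each containing exactly one of $v_0,\dots,v_p$. Contracting them gives a tree on $\{v_0,\dots,v_p\}$ with edge set $\mathcal B$, which we root at $v_0$. In this tree each $V_{v_i}$ with $i\ge1$ is the position of its parent, plus a constant, plus or minus the increment of its own edge. Integrating these increments one at a time, starting from the leaves, we get by \eqref{smooth}
$$\Pi\lesssim\prod_{b\in\mathcal B}(1+\ell_b)^{-\alpha/2}.$$
The same bound holds for the right branches of the first tree, and for the left and the right branches of the second one. These four families partition the branches, so the geometric mean of the four bounds is $\Pi\lesssim\prod_b(1+\ell_b)^{-\alpha/8}$. As $\alpha<8$, the sum \eqref{diagram} is at most a constant times
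$$\Big(\sum_{\ell\ge0}(1+\ell)^{-\alpha/8}e^{-\ell^2/(n+1)}\Big)^{4p}\lesssim(n+1)^{p(2-\alpha/4)},$$
as required. \hfill$\square$

\section{Proof of Propositions \ref{prop.pos} and \ref{prop.low}}\label{sec.two}
\begin{proof}[Proof of Proposition \ref{prop.pos}]
As in \cite{ASS18,BH25}, we use steps that do not change the range. Call a leaf \emph{redundant} if it has a sibling immediately before it with the same position. Deleting all redundant leaves of $T_n$ gives a tree with the same range and no redundant leaf, which we call the core. Let $M_n$ be its number of edges.

A given core with $k$ edges comes from exactly $\binom{n-1}{k-1}$ trees with $n$ edges, since the $n-k$ leaves are to be inserted right after its $k$ non-root vertices. All these trees are equally likely. Thus, given $M_n=k$, the law of the core does not depend on $n$. Moreover, for $n':=n+\lfloor\sqrt n\rfloor$,
\begin{equation}\label{ratio}
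\bP[M_{n'}=k]=c(n)\,\bP[M_n=k]\prod_{j=n}^{n'-1}\frac1{j+1-k},\qquad 1\le k\le n,
\end{equation}
with $c(n)$ independent of $k$.

Given the genealogy, $n-M_n$ is binomial with success probability $1/(2d)$, and with as many trials as there are patterns down-up-down in the contour. By the cycle lemma this number differs by $O(1)$ from the same count in a uniform arrangement of $n$ ups and $n+1$ downs. Hence it has mean $n/4+O(1)$ and variance $O(n)$. So for $B$ large enough, the window $\{k:|k-(1-\frac1{8d})n|\le B\sqrt n\}$ has probability at least $1/2$ for both $M_n$ and $M_{n'}$. On this window the product in \eqref{ratio} varies by a bounded factor, so the two laws are comparable there.

Consequently $\CC_n$ and $\CC_{n'}$ can be coupled to be equal with probability bounded away from zero. If $\sigma_d$ were zero, \eqref{mean} would give $(\CC_{n'}-\CC_n)/\sqrt n\to\gamma_d>0$ in probability under any coupling, a contradiction.
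\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.low}]
Let $r:=\delta n^{1/4}$. For fixed $\delta$, the variables $n^{-\kappa}G^r[\mu_n,\mu_n]$ are bounded and converge in law to $\Xi_\delta$, jointly for finitely many values of $\delta$. By \eqref{trunc} and Proposition \ref{prop.mom}, the toll of the functional $(G-G^r)[\mu_T,\mu_T]$ satisfies $\|\tau_k\|_2\lesssim r^{1/2}(k+1)^{\kappa-1/8}$. Since $\kappa-\frac18>\frac12$, Lemma \ref{lem.toll}(i) gives
$$\var\big(\EE_n-G^r[\mu_n,\mu_n]\big)\lesssim\delta\,n^{2\kappa}.$$
It follows that $\var(\Xi_\delta-\Xi_{\delta'})\lesssim\delta\vee\delta'$, so that $\Xi$ exists, and that $n^{-\kappa}(\EE_n-\E[\EE_n])$ converges to it in law. All moments converge, by \eqref{tolls} and Lemma \ref{lem.toll}(i) and (iii).

The centered toll of $\EE$ has $L^p$-norm at most $4\max_{k\le n}\|\EE_k-\E[\EE_k]\|_p$. By \eqref{center}, there is thus a constant $C$, independent of $p$, such that
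\begin{equation}\label{upperI}
\limsup_{n\to\infty}n^{-\kappa}\|I_n\|_p\le4\|\Xi\|_p+C.
\end{equation}
For $h\in(0,1]$, consider the event that $T^1$ and $T^2$ both have at least $n/4$ edges and height at most $h\sqrt n$. The height of $T_k$ divided by $\sqrt{2k}$ converges to the maximum of the normalized Brownian excursion, which is smaller than $x\le 1$ with probability at least $e^{-C/x^2}$, see \cite{BPY,LGM}. So for large $n$ our event has probability at least $e^{-C/h^2}$. On it, \eqref{smooth} shows that the conditional expectation of $I_n$ given the genealogy is at least $ch^{1-d/2}n^\kappa$. Jensen's inequality with $h=p^{-1/2}$, together with \eqref{upperI}, yields
$$\|\Xi\|_p\ge c\,p^{(d-2)/4}-C,$$
with $c,C>0$ independent of $p$. For a constant or Gaussian variable this norm would be $O(\sqrt p)$.
\end{proof}

\section{Interaction of the ranges and proof of Theorem C}\label{sec.C}
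\subsection{The equilibrium measure seen from a distance}
Fix $r\ge1$ and $\lambda\in[0,1]$, and define
$$\Delta^+(T):=\sup_f\,\langle e_T-\lambda\mu_T,f\rangle,\qquad \Delta(T):=\sup_f\,|\langle e_T-\lambda\mu_T,f\rangle|,$$
where $f$ runs over the $(1/r)$-Lipschitz functions from $\Z^d$ to $[0,1]$. Both lie in $[0,|T|+1]$.

\begin{lemma}\label{lem.hom}
For all $k\le n$ and $1\le m\le n$,
\begin{align*}
\E[\Delta^+(T_k)]&\lesssim\frac nm\max_{j\le m}\E[(\CC_j-\lambda j)_+]+\frac{nm^{1/4}}r,\\
\E[\Delta(T_k)]&\lesssim\frac nm\max_{j\le m}\|\CC_j-\lambda j\|_1+\|\CC_k-\lambda k\|_1+\frac{nm^{1/4}}r.
\end{align*}
\end{lemma}
\begin{proof}
Let $P$ run over the $m$-pieces of $T=T_k$. Then $\mu_T=\sum_P\mu_P$, and $\sum_Pe_P-e_T$ is a nonnegative measure with mass
$$\sum_P\big(\cp(P)-\lambda|P|\big)-\big(\cp(T)-\lambda k\big).$$
Moreover, if $x_P$ is any site of the range of $P$,
$$\big|\langle e_P-\lambda\mu_P,f\rangle-(\cp(P)-\lambda|P|)f(x_P)\big|\le 3|P|\diam(P)/r.$$
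Sum over $P$, take the supremum over $f$, and use \eqref{diam} and \eqref{pieces}.
\end{proof}

Let $h$ be an even $(H/r)$-Lipschitz function with values in $[0,H]$, and set $W:=\lambda n+\max_i\cp(T^i)$. Then
\begin{equation}\label{bilinear}
\begin{aligned}
h[e_i,e_j]-\lambda^2h[\mu^i,\mu^j]&=\langle e_i-\lambda\mu^i,h*e_j\rangle+\lambda\langle e_j-\lambda\mu^j,h*\mu^i\rangle\\
&\le HW\big(\Delta^+(T^i)+\Delta^+(T^j)\big),
\end{aligned}
\end{equation}
and the absolute value obeys the same bound with $\Delta$ in place of $\Delta^+$. By Lemma \ref{lem.chi},
$$\chi_n=\sum_{i\ne j}\Big((G-G^r)[\hat e_i,e_j]+G^r[e_i,e_j]-G^r[e_i-\hat e_i,e_j]\Big).$$
Put $\widetilde J_n^\alpha:=\sum_{i\ne j}f_\alpha[e_i,e_j]$, which is at most $J_n^\alpha$. Using \eqref{trunc} with $\eta=1$ and \eqref{bilinear} with $h=G^r$, we obtain
\begin{equation}\label{main}
|\chi_n-\lambda^2I_n|\lesssim r\big(\widetilde J_n^{d-1}+\lambda^2J_n^{d-1}\big)+r^{2-d}\,W\Big(\chi_n+\sum_i\Delta(T^i)\Big).
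\end{equation}

\subsection{Dimensions $7$ and $8$}
Take $\lambda=\gamma_d$, $m=\lfloor\sqrt n\rfloor$ and $r=n^{1/4-\eta}$, with $\eta=1/64$. By \eqref{tolls}, \eqref{mean} and Lemma \ref{lem.toll}, one has $\|\CC_j-\gamma_dj\|_1\lesssim(j+1)^{3/4}$. Lemma \ref{lem.hom} then gives $\E[\Delta(T^i)]\lesssim n^{7/8+\eta}$. Since $W\lesssim n$, Proposition \ref{prop.mom} and \eqref{main} yield
$$\|\chi_n-\gamma_d^2I_n\|_1\lesssim n^{\kappa-\eta}+n^{\kappa+(d-1)\eta-1/8}\lesssim n^{\kappa-\eta}.$$
Interpolating with \eqref{tolls} for $p=4$ gives $\|\chi_n-\gamma_d^2I_n\|_2\lesssim n^{\kappa-\eta/3}$. This is the norm of the toll of $\cp+\gamma_d^2\EE$, so Lemma \ref{lem.toll}(i) proves Theorem C for $d\in\{7,8\}$.

\subsection{Dimension $6$}
Let $x_n:=\E[\CC_n]$, let $a_n$ be as in Lemma \ref{lem.rec}, and put $a_y:=a_{\lceil y\rceil}$ for real $y>0$. Then
\begin{equation}\label{flow}
x_n=na_n-\E[\chi_n],\qquad a_{n-1}-a_n=\frac{3\,\E[\chi_n]}{2n(n-1)}.
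\end{equation}
In particular $(a_n)$ is nonincreasing, $x_n\le na_n$, and $a_n\gtrsim1/\log n$ by \eqref{mean}.

\underline{Step 1.} We show that $a_n\lesssim1/\log n$. The capacity is at most the sum of the capacities of the $\lfloor\sqrt n\rfloor$-pieces. Given their sizes, this sum has mean at most $na_{n^{1/4}}+\sum_P(n^{1/4}+1)$, and variance at most $\sum_P(\sqrt n+1)^2$. By \eqref{pieces},
\begin{equation}\label{upper}
\E[(\CC_n-na_{n^{1/4}})_+]\lesssim n^{3/4}.
\end{equation}
Since $\CC_k\le k+1$, distinguishing between $k<\sqrt n$ and $k\ge\sqrt n$ gives $\|\CC_k\|_2\lesssim na_{n^{1/8}}$ for all $k\le n$.

Next, $\sum_i|\hat e_i|\ge\max(|e_1|,|e_2|)$, and $\sum_{j\ne i}|e_j|\ge\min(|e_1|,|e_2|)$ for each $i$. With $D_i:=(1+\diam(T^i)/n^{1/4})^4$, Lemma \ref{lem.chi} therefore gives
$$\chi_n\gtrsim\frac{\cp(T^1)\cp(T^2)}{n\,D_1D_2D_3}.$$
Condition on the sizes. By Cauchy--Schwarz and \eqref{diam}, the mean of $1/D_3$ is bounded below, and that of $\cp(T^i)/D_i$ is at least a constant times $x_{n_i}^2/(na_{n^{1/8}})$. Furthermore, by \eqref{sizes} and \eqref{partial},
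$$\E[x_{n_1}x_{n_2}]\ge\frac1{2n+1}\Big(\sum_{k\le n/2}b_kx_k\Big)^2\gtrsim n^2a_n^2 .$$
Hence $\E[\chi_n]\gtrsim na_n^4/a_{n^{1/8}}^2$. Set $N_j:=2^{8^j}$ and $y_j:=8^ja_{N_j}$. Summing \eqref{flow} over $N_j<n\le N_{j+1}$ gives $y_{j+1}^4\le Cy_jy_{j-1}^2$. So $(y_j)$ is bounded, as wanted.

\underline{Step 2.} We show that for $\alpha\in\{4,5\}$ and all $p$,
\begin{equation}\label{six}
\|\widetilde J_n^\alpha\|_p\lesssim\frac{n^{2-\alpha/4}}{(\log n)^2},\qquad\text{and therefore}\qquad\|\chi_n\|_p\lesssim\frac n{(\log n)^2}.
\end{equation}
Take $\lambda=a_{n^{1/16}}$, which is $O(1/\log n)$, together with $m=\lfloor\sqrt n\rfloor$ and $r=n^{1/4-\eta}$, where $\eta=1/(100p)$. For $j\le m$ one has $\E[(\CC_j-\lambda j)_+]\lesssim m^{3/4}$: use \eqref{upper} if $j\ge n^{1/4}$, and $\CC_j\le j+1$ otherwise. By Lemma \ref{lem.hom}, $\E[\Delta^+(T^i)]\lesssim n^{9/10}$, and thus $\|\Delta^+(T^i)\|_p\lesssim n^{1-1/(10p)}$.

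Apply \eqref{bilinear} to $h=f_\alpha\wedge r^{-\alpha}$, and note that $f_\alpha-h\le r^{1/2}f_{\alpha+1/2}$. Proposition \ref{prop.mom} gives
$$\|\widetilde J_n^\alpha\|_p\lesssim n^{2-\alpha/4}\big(n^{-\eta/2}+\lambda^2+n^{\alpha\eta-1/(10p)}\big),$$
which proves \eqref{six}.

\underline{Step 3.} We show that
\begin{equation}\label{six.hom}
\|\chi_n-a_n^2I_n\|_2=o(\varphi_n).
\end{equation}
By \eqref{six}, Lemma \ref{lem.toll}(i) applies with $\theta=\frac34$ and $A=Cn^{1/4}/(\log n)^2$, so $\var(\CC_n)\lesssim\varphi_n^2$. Combined with \eqref{flow} and \eqref{six}, this gives for $1\le j\le n$,
$$\|\CC_j-a_nj\|_1\lesssim\sqrt n+\frac{j\,(1+\log(n/j))}{(\log n)^2}.$$
Now take $\lambda=a_n$, $m=\lfloor n/(\log n)^8\rfloor$ and $r=\delta n^{1/4}$, with $\delta\in(0,1)$ fixed. Lemma \ref{lem.hom} yields $\E[\Delta(T^i)]\lesssim\delta^{-1}\varphi_n\log\log n=o(n/\log n)$. Since $\E[W]\lesssim n/\log n$, the last term in \eqref{main} is $o(\varphi_n)$ in probability. The other term has mean $O(\delta\varphi_n)$, by \eqref{six} and Proposition \ref{prop.mom}. As $\delta$ is arbitrary, $(\chi_n-a_n^2I_n)/\varphi_n$ tends to zero in probability. It is also bounded in $L^4$, whence \eqref{six.hom}.

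\underline{Step 4.} By \eqref{flow} and \eqref{six}, $a_{n-1}\sim a_n$. Using \eqref{six.hom}, we get
$$\frac1{a_n}-\frac1{a_{n-1}}=\frac{3\,\E[I_n]}{2n(n-1)}+o\Big(\frac1n\Big).$$
Lemma \ref{lem.rec}, applied to the sequence $\E[\EE_n]$, then shows that $1/a_n=\E[\EE_n]/n+o(\log n)$. By re-rooting invariance, \eqref{count} and \eqref{smooth},
$$\frac{\E[\EE_n]}n=\sum_{\ell=1}^nq_n(\ell)\,\frac{\E[G(S_{\ell-1})]+\E[G(S_\ell)]}2\sim\sum_{\ell\le\sqrt n}\frac{27}{\pi^3\ell}\sim\frac{27}{2\pi^3}\log n .$$
Thus $a_n\sim\lambda_n$, with $\gamma_6=2\pi^3/27$.

Finally, fix $n$ and consider the functional $\cp+\lambda_n^2\EE$. Its toll satisfies $\|\tau_k\|_2\lesssim(k+1)/\log^2(k+2)$ for all $k\le n$. By \eqref{six.hom}, it also satisfies $\|\tau_k\|_2=o(\varphi_n)$ uniformly in $\delta n\le k\le n$, for each $\delta>0$. So Lemma \ref{lem.toll}(i) applies with $\theta=\frac34$ and $A=o(n^{1/4}/(\log n)^2)$, which proves Theorem C for $d=6$. \hfill$\square$

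\section{Proof of Proposition \ref{prop.eight}}\label{sec.eight}
Here $d=8$. By \eqref{tolls} and Lemma \ref{lem.toll}, $\E[\EE_n]=an+O(\sqrt n)$ for some $a$. We first compute the variance for a tree of random size.

Let $\eps\in(0,\frac12)$, $s:=1-\eps$ and $L:=\log(1/\eps)$. All error terms below are uniform in $\eps$. Consider the following branching walk. A particle at $y$ has two children with probability $s/2$, and none otherwise. The first child is at $y+X$, with $X$ a uniform unit vector, and the second one is at $y$.

View each branching as an edge from $y$ to $y+X$. The first child generates the subtree above this edge, and the second child the subtrees at $y$ which come after it. This defines a plane tree $T$. Its number $N$ of edges satisfies
\begin{equation}\label{lawN}
\bP[N=n]=\frac{1+\eps}2\cdot\frac{b_n}{n+1}(1-\eps^2)^n,\qquad\E[N]=\frac s{2\eps},
\end{equation}
and given $N=n$ it is distributed as $T_n$. There are $2N+1$ particles, and those other than the ancestor have occupation measure $\nu:=2\mu_T$. Set
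$$Z:=G[\nu,\nu]-2a|\nu|=4(\EE(T)-aN),\qquad\text{so that}\qquad|\E[Z\mid N]|\lesssim\sqrt N.$$

\underline{Step 1: kernels.} Let $Q_t$ be the law at time $t$ of the lazy walk, which stays put with probability $1/2$. Define
$$g:=\sum_{t\ge0}s^tQ_t,\qquad U:=G*g,\qquad K:=g*U.$$
Since $G=\frac12\sum_tQ_t$, each of $g$, $g*g$, $U$, $K$ has the form $\sum_tc_t(s)Q_t$, with $s^tc_t(1)\le c_t(s)\le c_t(1)$. The coefficients $c_t(1)$ are respectively $1$, $t+1$, $\frac12(t+1)$ and $\frac14(t+1)(t+2)$. We use $1-s^t\le\sqrt{\eps t}$, the Gaussian bounds on $Q_t$ and its gradient, and the local central limit theorem, in which $Q_t(x)$ is approximated by $(8/(\pi t))^4e^{-8|x|^2/t}$ (see \cite[Chapter 2]{LL}). This gives
$$g\lesssim f_6,\qquad g*g+U\lesssim f_4,\qquad K\lesssim f_2,\qquad|\nabla U|\lesssim f_5,\qquad|\nabla K|\lesssim f_3,$$
and, with $\beta:=128/\pi^4$,
$$g=\frac{16}{\pi^4}f_6+O(f_7+\sqrt\eps f_5),\quad g*g=\frac{64}{\pi^4}f_4+O(f_5+\sqrt\eps f_3),\quad K=\beta f_2+O(f_3+\sqrt\eps f_1).$$
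Since $s^t\lesssim(\eps(1+t))^{-1/2}$, one also has $g\lesssim\eps^{-1/2}f_7$ and $g*g\lesssim\eps^{-1/2}f_5$. The unit sphere of $\R^8$ has area $\pi^4/3$. Splitting the sums at $|x|=\eps^{-1/2}$, we get
\begin{equation}\label{sums}
\sum_xg(x)f_2(x)=\frac83L+O(1),\qquad\sum_x(g*g)(x)K(x)^2=\frac{32}3\beta^2L+O(1).
\end{equation}
The second estimate also holds with $g*g$ replaced by its average over the neighbors of $x$.

Let $\nu'$ be the occupation measure, ancestor included, of the branching walk started at $x$, and let $B$ be Bernoulli with mean $s/2$, independent of $X$. Revealing the particles one at a time shows that for bounded $h$,
\begin{equation}\label{linear}
\begin{aligned}
\E[\langle\nu',h\rangle]&=(g*h)(x),\\
\var(\langle\nu',h\rangle)&=\sum_yg(y-x)\var\big(B\,[(g*h)(y)+(g*h)(y+X)]\big).
\end{aligned}
\end{equation}

\underline{Step 2: a martingale.} Explore the particles in depth-first order, first child first. Consider the moment just before the offspring $(B_v,X_v)$ of a particle $v$ at $y$ is revealed. Let $\rho_v$ be the conditional expectation, at this moment, of $\nu$ minus the occupation measure of the strict descendants of $v$. These descendants are conditionally independent of all the other particles. So the increment of the Doob martingale of $Z$ at this step is
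$$\mathcal D_v=B_v\Psi_v-\tfrac s2\,\E_{X_v}[\Psi_v],\qquad\Psi_v:=2(U*\rho_v)(y)+2(U*\rho_v)(y+X_v)+c_\eps.$$
Here $c_\eps$ collects the mean energy and mass of the descendants. By lattice symmetry it is deterministic.

The mean number of particles is $1/\eps$. Let $\widehat\E$ refer to a typical particle, so that $\E[\sum_v\,\cdot\,]=\eps^{-1}\widehat\E[\,\cdot\,]$ and $\var(Z)=\eps^{-1}\widehat\E[\mathcal D^2]$. The generation $H$ of the typical particle satisfies $\widehat\bP[H\ge j]=s^j$. Seen from this particle, its ancestral line is an independent lazy walk $Y_0=0,\dots,Y_H$. If step $j$ is a move, the corresponding sibling is at $Y_j$ and is unexplored. Otherwise the sibling is at a uniform neighbor of $Y_j$, and has generated an independent, fully explored occupation measure $\nu_j$. Hence
\begin{equation}\label{Phi}
\Phi:=(U*\rho)(y)=\sum_{j<H}U(Y_j)+\sum_{j=1}^H\xi_j,\qquad\xi_j:=\begin{cases}K(Y_j)&\text{if }Y_j\ne Y_{j-1},\\ \langle\nu_j,U\rangle&\text{if }Y_j=Y_{j-1}.\end{cases}
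\end{equation}
The first bound in \eqref{smooth} holds for the lazy walk too. With Minkowski's inequality it gives
\begin{equation}\label{errors}
\Big\|\sum_{j\le H}(f_3+\sqrt\eps f_1)(Y_j)\Big\|_2\lesssim\sum_{j\ge0}s^{j/2}\big((1+j)^{-3/2}+\sqrt\eps\,(1+j)^{-1/2}\big)\lesssim1.
\end{equation}
Now $|\Psi-4\Phi-c_\eps|\lesssim(f_5*\rho)(y)$, and the latter is given by \eqref{Phi} with $f_5$ and $g*f_5\lesssim f_3$ in place of $U$ and $K$. Its conditional mean given $(H,Y)$ is bounded in $L^2$ by \eqref{errors}. By \eqref{linear}, its conditional variance has expectation $O(\sum_x f_4(x)f_3(x)^2)=O(1)$. Thus, up to errors bounded in $L^2$,
\begin{equation}\label{approxD}
\Psi=4\Phi+c_\eps\qquad\text{and}\qquad\mathcal D=(B-\tfrac s2)(4\Phi+c_\eps).
\end{equation}

There is no need to compute $c_\eps$. Indeed $\sum_v(B_v-\frac s2)=\eps N-\frac s2$, so orthogonality of martingale increments gives
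$$\eps\cov(Z,N)=\frac{1-\eps^2}{4\eps}\,\widehat\E[\Psi].$$
By \eqref{lawN}, $|\cov(Z,N)|\lesssim\E[N^{3/2}]\lesssim\eps^{-2}$, whence $\widehat\E[\Psi]=O(1)$. With \eqref{approxD}, we conclude that
\begin{equation}\label{ZPhi}
\sqrt{\eps\var(Z)}=2\sqrt{(1-\eps^2)\var(\Phi)}+O(1),
\end{equation}
where the variance of $\Phi$ is taken under $\widehat\bP$.

\underline{Step 3: the variance of $\Phi$.} Given $(H,Y)$, the $\xi_j$ are independent. One has
$$\var\big(B\,[K(y)+K(y+X)]\big)=(1-\eps^2)K(y)^2+O(f_5(y)).$$
The mean occupation measure of the explored siblings is $s/2$ times the neighbor average of $g$. The choice of the neighbor adds only $O(f_6(Y_j))$ to the variance of $\xi_j$. Therefore \eqref{linear} and \eqref{sums} give
\begin{equation}\label{part1}
\widehat\E[\var(\Phi\mid H,Y)]=\frac{16}3\beta^2L+O(1).
\end{equation}

By \eqref{errors}, $\widehat\E[\Phi\mid H,Y]$ equals $\beta\sum_{j<H}f_2(Y_j)$, up to an error bounded in $L^2$. Let $u(x):=\log(1+|x|^2)$. By Taylor's formula, the increment of $u$ over one lazy step from $x$ has mean $\frac38f_2(x)+O(f_3(x))$ and variance $\frac14f_2(x)+O(f_3(x))$. So, again up to an error bounded in $L^2$,
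$$\frac38\sum_{j<H}f_2(Y_j)=u(Y_H)-\Lambda_H,$$
where $\Lambda$ is the martingale part of $u(Y)$. By \eqref{sums}, $\var(\Lambda_H)=\frac23L+O(1)$.

On the other hand $\|u(Y_H)-L\|_2=O(1)$. Indeed, $(1+|Y_j|^2)/(1+j)$ and its inverse have bounded means, and $\log(\eps(1+H))$ is bounded in $L^2$. It follows that
\begin{equation}\label{part2}
\var\big(\widehat\E[\Phi\mid H,Y]\big)\sim\Big(\frac83\Big)^2\cdot\frac23\,\beta^2L=\frac{128}{27}\beta^2L .
\end{equation}
Adding \eqref{part1} and \eqref{part2} gives $\var(\Phi)\sim\frac{272}{27}\beta^2L$ as $\eps\to0$. Let $v_n:=\var(\EE_n)$. Since $\var(Z)=16\,\E[v_N]+O(\E[N])$, we deduce from \eqref{ZPhi} that
\begin{equation}\label{averaged}
\E[v_N]\sim\frac{\Sigma L}\eps,\qquad\Sigma:=\frac{68}{27}\beta^2=\frac{17\cdot2^{16}}{27\pi^8}.
\end{equation}

\underline{Step 4: fixed size.} Take $\eps=n^{-1/2}$, and let $N^*$ have the size-biased law of $N$. By \eqref{lawN} and \eqref{averaged}, $\E[v_{N^*}/N^*]\sim\Sigma\log n$. Also $\bP[N^*=k]\lesssim(nk)^{-1/2}e^{-k/n}$, so that $\log(N^*/n)$ is bounded in $L^2$.

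Let $w_k$ be as in the proof of Lemma \ref{lem.toll}, for $F=\EE$. Suppose that $w_k\lesssim(\log k)^{2\zeta}$ for some $\zeta\in(0,1]$. Then \eqref{var.rec} with $\theta=\frac12$ gives
$$|v_k/k-w_n|\lesssim\big(1+|\log(k/n)|\big)\big(\log(k\vee n)\big)^\zeta,$$
and taking $k=N^*$ yields
$$w_n=(\Sigma+o(1))\log n+O((\log n)^\zeta).$$
The assumption holds with $\zeta=1$ by Lemma \ref{lem.toll}(i). The last display then shows that it holds with $\zeta=\frac12$. Using it once more gives $v_n/n\sim w_n\sim\Sigma\log n$. \hfill$\square$

\section{Proof of Theorem B}\label{sec.B}
By \eqref{tolls}, \eqref{six}, Theorem A and Lemma \ref{lem.toll}(iii), for all $d\ge6$ and all $p$,
\begin{equation}\label{allmom}
\|\CC_n-\E[\CC_n]\|_p\lesssim\varphi_n .
\end{equation}
So it is enough to prove convergence in law. For $d\in\{6,7\}$ one has $\lambda_n^2n^\kappa=\gamma_d^2\varphi_n$, and the result follows from Theorem C and Proposition \ref{prop.low}.

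Assume now that $d\ge8$. Fix an integer $h$, and perform $h$ rounds of splitting, in which every part is split. This produces $3^h$ parts $P$, which are independent uniform trees given their sizes. Let $X_P$ be $\cp(P)$ minus its conditional mean given the sizes. By \eqref{center} and \eqref{tolls},
$$\Big\|\CC_n-\E[\CC_n]-\sum_PX_P\Big\|_2\lesssim3^hn^\kappa=o(\varphi_n).$$
The sizes add up to $n$ and their number is fixed. So by Theorem A, the conditional variance of $\sum_PX_P$ is equivalent to $\sigma_d^2\varphi_n^2$, uniformly in the sizes. By \eqref{allmom}, the conditional third absolute moments add up to $O(\varphi_n^3\sum_P(|P|/n)^{3/2})$. Finally \eqref{sizes} gives $3\E[n_1^{3/2}]\sim\frac34n^{3/2}$, and by iteration $\E[\sum_P(|P|/n)^{3/2}]\to(3/4)^h$.

We apply the Berry--Esseen inequality conditionally on the sizes. For every real $x$, it gives
$$\limsup_{n\to\infty}\Big|\bP\big[\CC_n-\E[\CC_n]\le x\,\sigma_d\varphi_n\big]-\bP[\mathcal N(0,1)\le x]\Big|\le C\,(3/4)^h,$$
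with $C$ independent of $h$. Letting $h\to\infty$ proves the central limit theorem. The centering can be changed to $\gamma_dn$ by \eqref{mean}. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{Ald93} D. Aldous. Tree-based models for random distribution of mass. \emph{J. Stat. Phys.} 73 (1993).
\bibitem{Ald94} D. Aldous. Recursive self-similarity for random trees, random triangulations and Brownian excursion. \emph{Ann. Probab.} 22 (1994).
\bibitem{ASS18} A. Asselah, B. Schapira, P. Sousi. Capacity of the range of random walk on $\Z^d$. \emph{Trans. Amer. Math. Soc.} 370 (2018).
\bibitem{ASS19} A. Asselah, B. Schapira, P. Sousi. Capacity of the range of random walk on $\Z^4$. \emph{Ann. Probab.} 47 (2019).
\bibitem{BH23} T. Bai, Y. Hu. Convergence in law for the capacity of the range of a critical branching random walk. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{BH25} T. Bai, Y. Hu. A central limit theorem for the range of random walk indexed by an infinite tree. arXiv:2511.17101.
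\bibitem{BW} T. Bai, Y. Wan. Capacity of the range of tree-indexed random walk. \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{BPY} P. Biane, J. Pitman, M. Yor. Probability laws related to the Jacobi theta and Riemann zeta functions, and Brownian excursions. \emph{Bull. Amer. Math. Soc.} 38 (2001).
\bibitem{Chang} Y. Chang. Two observations on the capacity of the range of simple random walks on $\Z^3$ and $\Z^4$. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{HN} H.-K. Hwang, R. Neininger. Phase change of limit laws in the quicksort recurrence under varying toll functions. \emph{SIAM J. Comput.} 31 (2002).
\bibitem{JO} N. Jain, S. Orey. On the range of random walk. \emph{Israel J. Math.} 6 (1968).
\bibitem{JM} S. Janson, J.-F. Marckert. Convergence of discrete snakes. \emph{J. Theoret. Probab.} 18 (2005).
\bibitem{LL} G. F. Lawler, V. Limic. \emph{Random Walk: A Modern Introduction.} Cambridge University Press, 2010.
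\bibitem{LG86} J.-F. Le Gall. Propri\'et\'es d'intersection des marches al\'eatoires. I. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{LGL15} J.-F. Le Gall, S. Lin. The range of tree-indexed random walk in low dimensions. \emph{Ann. Probab.} 43 (2015).
\bibitem{LGL16} J.-F. Le Gall, S. Lin. The range of tree-indexed random walk. \emph{J. Inst. Math. Jussieu} 15 (2016).
\bibitem{LGM} J.-F. Le Gall, G. Miermont. Scaling limits of random trees and planar maps. \emph{Clay Math. Proc.} 15 (2012).
\bibitem{Sch} B. Schapira. Capacity of the range in dimension $5$. \emph{Ann. Probab.} 48 (2020).
\end{thebibliography}

\end{document}
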